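\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}

\newcommand{\z}{\mathbb Z}
\newcommand{\n}{\mathbb N}
\newcommand{\real}{\mathbb R}
\newcommand{\pl}{\mathfrak v}
\newcommand{\bm}{\mathbf m}

\begin{document}

\title[Piecewise affine maps with algebraic coefficients]{Contracting orbits of piecewise affine maps with algebraic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every piecewise affine contraction of the interval with algebraic coefficients is asymptotically periodic, and that reachability is decidable for such maps. More generally, for arbitrary algebraic slopes, an orbit with negative Lyapunov exponent has an eventually periodic itinerary. This extends theorems of Laurent and Nogueira \cite{LN1, LN2} and of Gaiv\~ao, Laurent and Nogueira \cite{GLN} on maps with two branches. The proof combines the right-special word method of Dykstra, Ormes and Pavlov \cite{DOP} with the Subspace Theorem.
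\end{abstract}

\maketitle

\section{introduction} \label{introduction}

This paper concerns discontinuous maps of the interval. A map $f:[0,1] \to [0,1]$ is {\em piecewise affine} if there are {\em partition points} $0 = p_0 < \cdots < p_k = 1$ such that $f$ is affine on each $(p_{i-1}, p_i)$. We do not ask that $f$ be injective or preserve orientation. The {\em pieces} of $f$ are these $k$ open intervals and the $k+1$ partition points, and the {\em itinerary} of $x$ is the sequence of pieces visited by its orbit. We call $f$ a {\em contraction} if all slopes have absolute value less than $1$. We call $f$ {\em algebraic} if its slopes, its intercepts, and the numbers $p_i$ and $f(p_i)$ are all algebraic.

In natural families of contractions, almost every map is asymptotically periodic \cite{NPR}. There are exceptions, however. For $0 < \lambda < 1$ and uncountably many $b$, the map $x \mapsto \lambda x + b \bmod 1$ has irrational rotation number and a Cantor attractor \cite{BC}. Pires \cite{P} shows that codings of minimal interval exchanges also arise as itineraries of contractions. This leads to the question we address: can an algebraic contraction have an aperiodic itinerary?

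In \cite{LN1}, Laurent and Nogueira show that the rotation number of $x \mapsto \lambda x + b \bmod 1$ is rational whenever $\lambda$ and $b$ are algebraic. This is extended to injective, non-surjective maps with two increasing branches in \cite{LN2, GLN}. These proofs rest on the transcendence of values of Hecke--Mahler series, which is relevant because the aperiodic itineraries are Sturmian. With more branches, an injective contraction still has itineraries of linear complexity \cite{CGM}. If all slopes equal $1/b$ for an integer $b$, one can then appeal to the theorem of Adamczewski and Bugeaud \cite{AB}. For other slopes, the transcendence results we know of require special words, such as Sturmian, automatic or certain dendric words \cite{LOW, AF, N, SS}. To our knowledge, the question has remained open for three or more branches, even for rational coefficients. We answer it in general.

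\begin{theorem} \label{contractionintro}
Let $f$ be an algebraic piecewise affine contraction. Then every $x \in [0,1]$ has an eventually periodic itinerary. Moreover, there is a finite set which contains the limit points of all orbits.
\end{theorem}

Contraction is only needed on average, and only along the orbit in question. In Section \ref{orbits} we prove our main result, in which the slopes may have any size and $x$ need not be algebraic.

\begin{theorem} \label{mainintro}
Let $f$ be an algebraic piecewise affine map, and let $x$ be a point whose orbit avoids the partition points and the pieces of slope zero. If
\[ \liminf_{n \to \infty} \frac{1}{n} \log |(f^n)'(x)| < 0, \]
then the itinerary of $x$ is eventually periodic.
\end{theorem}

The examples above show that $f$ must be assumed algebraic, and rotation by $\sqrt 2 - 1$ shows that the inequality must be strict.

Section \ref{applications} contains the proof of Theorem \ref{contractionintro} and three further consequences. The first is an analogue for discontinuous maps of Przytycki's theorem \cite{Pr} that Lyapunov exponents are nonnegative.

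\begin{theorem} \label{measureintro}
If $f$ is an algebraic piecewise affine map and $\mu$ is a nonatomic invariant probability measure, then $\int \log |f'| \, d\mu \geq 0$. If $f$ is injective, then equality holds.
\end{theorem}

The second removes the restriction to two branches from the rationality theorems of \cite{LN1, LN2, GLN}.

\begin{theorem} \label{rotationintro}
Let $F: \real \to \real$ be strictly increasing with $F(x+1) = F(x)+1$, and suppose that $f = F \bmod 1$ is an algebraic piecewise affine map. If $F$ is not continuous, then its rotation number $\lim_{n} F^n(x)/n$ is rational.
\end{theorem}

The third concerns the {\em reachability problem}: given an algebraic piecewise affine map $f$ and algebraic points $x$ and $y$, decide whether $f^n(x) = y$ for some $n$. Koiran, Cosnard and Garzon \cite{KCG} show that the two-dimensional version is undecidable, and they leave the one-dimensional version open. Ghahremani, Kelmendi and Ouaknine \cite{GKO} prove decidability for injective maps with two branches.

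\begin{theorem} \label{reachintro}
The reachability problem is decidable for algebraic piecewise affine contractions, and for the maps $f$ of Theorem \ref{rotationintro} with $F$ not continuous.
\end{theorem}

Our starting point is the method by which Dykstra, Ormes and Pavlov bound the number of generic measures of a subshift of linear complexity \cite[Section 5]{DOP}; see also \cite{CK}. At suitable lengths there are boundedly many right-special words, and every long enough window contains one. Hence a generic point contains right-special words that share its statistics. For us, such a word is strongly contracting, and it drives the orbit very close to a partition point. Shorter right-special words then cut the preceding stretch of orbit into blocks of boundedly many types. Pulling the partition point back through these blocks gives a bounded chain of algebraic numbers. In Section \ref{chains} we show that any such chain repeats a value, and this traps the orbit.

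\section{preliminaries}

\subsection{Words}
For a sequence $u$, write $u[s,t) = u_s \cdots u_{t-1}$. If $V$ is a finite word, then $c_V(n)$ denotes the number of distinct words of length $n$ in $V$. A word is {\em right-special in $V$} if it has two occurrences in $V$ that are followed by different letters.

\subsection{Itineraries} \label{itineraries}
Fix a piecewise affine map $f$. A piece is {\em regular} if it is an open interval on which the slope is nonzero. Since $f$ is constant on each of the other pieces, an orbit that visits one of them twice is eventually periodic. Every other orbit eventually stays in the regular pieces.

Let $\mathcal A$ be an alphabet indexing the regular pieces $I_a$, and let $f_a: \real \to \real$ be the affine bijection that agrees with $f$ on $I_a$. For a word $w = w_0 \cdots w_{n-1}$ over $\mathcal A$, put $f_w = f_{w_{n-1}} \circ \cdots \circ f_{w_0}$, and let $\lambda(w)$ be the slope of $f_w$. The set of points whose itinerary begins with $w$ is the (possibly empty) open interval
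\begin{equation} \label{cylinder}
I_w = \bigcap_{i=0}^{n-1} f_{w[0,i)}^{-1}(I_{w_i}).
\end{equation}

\begin{lemma} \label{trap}
Suppose that $I_v \neq \varnothing$ and $0 < \lambda(v) < 1$, and let $y$ be the fixed point of $f_v$. If $y \in \overline{I_v}$, then every point of $I_v$ has itinerary $v^\infty$. Conversely, if some point has itinerary $v^\infty$, then $y \in \overline{I_v}$.
\end{lemma}

\begin{proof}
For $x \in I_v$, the point $f_v(x)$ either equals $x$ or lies strictly between $x$ and $y$. So $y \in \overline{I_v}$ implies $f_v(I_v) \subset I_v$. Conversely, if $x$ has itinerary $v^\infty$, then the points $f_v^j(x) \in I_v$ converge to $y$.
\end{proof}

\subsection{Heights and the Subspace Theorem}
Let $K \subset \real$ be a number field. Normalize its absolute values $|\cdot|_\pl$ so that the product formula holds and the place $\pl_0$ given by $K \subset \real$ carries the usual absolute value. For $X \in K^N$, put
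\[ h(X) = \sum_\pl \log \max(1, |X_1|_\pl, \ldots, |X_N|_\pl). \]
For $x, y \in K$ we have $h(xy) \leq h(x) + h(y)$ and $h(x+y) \leq h(x) + h(y) + O(1)$. Some positive integer of height $O(h(x))$ multiplies $x$ into an algebraic integer. If $x \neq 0$, then $h(1/x) = h(x)$, and Liouville's inequality states that
\begin{equation} \label{liouville}
e^{-h(x)} \leq |x| \leq e^{h(x)}.
\end{equation}

Let $S$ be a finite set of places of $K$ containing the archimedean ones. We use two classical results. The first is Schlickewei's form of Schmidt's Subspace Theorem; see \cite[Section 2]{E2} for this formulation.

\begin{theorem}[\cite{Sch}] \label{subspace}
For each $\pl \in S$, let $L_{\pl,1}, \ldots, L_{\pl,N}$ be linearly independent linear forms in $N$ variables over $K$, and let $\eta > 0$. Then the vectors $X$ of $S$-integers with
\[ \prod_{\pl \in S} \prod_{i=1}^N |L_{\pl,i}(X)|_\pl \leq e^{-\eta h(X)} \]
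lie in finitely many proper linear subspaces of $K^N$.
\end{theorem}

\begin{theorem}[\cite{E1, PS}] \label{units}
Let $\alpha_1, \ldots, \alpha_N \in K$ be nonzero. The ratios $X_i/X_j$ take only finitely many values on those solutions of $\sum \alpha_i X_i = 0$ in $S$-units for which no proper nonempty subsum vanishes.
\end{theorem}

\section{Chains of affine contractions} \label{chains}

The goal of this section is the following proposition. Note that it makes no assumption on the order in which the maps $g_a$ are applied.

\begin{proposition} \label{chainprop}
Given $K$, $S$, $d \in \n$ and $A \geq 1$, there exist $M$ and $\ell_0$ such that the following holds for all $\ell \geq \ell_0$. For $1 \leq a \leq d$, let $g_a(y) = z_a y + b_a$, where $z_a$ is an $S$-unit, $b_a \in K$, and
\[ h(z_a) \leq A\ell, \qquad h(b_a) \leq A\ell, \qquad |z_a| \leq e^{-\ell/A}. \]
Let $y_0, \ldots, y_M \in K \cap [-A, A]$ satisfy $h(y_0) \leq A\ell$ and $y_i = g_{a_i}(y_{i+1})$ for some indices $a_0, \ldots, a_{M-1}$. Then three of $y_0, \ldots, y_M$ are equal.
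\end{proposition}

\subsection{Passing to a limit}
Suppose that the proposition fails. For each $n$, choose a counterexample with $M = n$ and $\ell = \ell_n \geq n$. Fix a nonprincipal ultrafilter on $\n$, and say that a property holds for {\em most} $n$ if it holds on a member of the ultrafilter.

Let $\mathcal F$ be the set of sequences $(x_n)$ in $K$ with $h(x_n) = O(\ell_n)$, where two sequences are identified if they agree for most $n$. This is a field, and it contains $K$ as the constant sequences. For nonzero $x \in \mathcal F$, define
\[ \nu(x) = \lim_n \frac{-\log |x_n|}{\ell_n}, \]
the limit being taken along the ultrafilter. It is finite by (\ref{liouville}). The function $\nu$ turns products into sums and vanishes on $K^*$. Put $\nu(0) = \infty$.

The counterexamples define elements $z_a, b_a, y_0, y_1, \ldots$ of $\mathcal F$. Letting $a_i$ be the $i$th index used for most $n$, we have
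\begin{equation} \label{limitchain}
y_{i+1} = (y_i - b_{a_i})/z_{a_i}, \qquad \nu(z_a) \geq 1/A, \qquad \nu(y_i) \geq 0,
\end{equation}
and no three of the $y_i$ are equal.

Let $\Gamma \subset \mathcal F^*$ be the group generated by the $z_a$. If a nonzero power of $z \in \Gamma$ is constant, then $z_n$ lies in a fixed finite set for most $n$, so $z$ is constant. Thus $\Gamma/(\Gamma \cap K^*)$ is a free abelian group. Choose $\zeta_1, \ldots, \zeta_r \in \Gamma$ representing a basis, and write $\zeta^\bm = \zeta_1^{m_1} \cdots \zeta_r^{m_r}$ for $\bm \in \z^r$. Each $\zeta^\bm$ is a sequence of $S$-units, and each $z_a$ is a constant times some $\zeta^\bm$.

The monomials $\zeta^\bm$ are linearly independent over $K$. Indeed, applying Theorem \ref{units} to a minimal relation would show that a ratio of two distinct monomials is constant. So $R = K[\zeta_1^{\pm 1}, \ldots, \zeta_r^{\pm 1}]$ is a ring of Laurent polynomials. Let $E \subset \mathcal F$ be its field of fractions.

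\subsection{A lower bound for sums}
In the next proof we multiply one small linear form by all monomials in a large box. This device is borrowed from Corvaja and Zannier \cite{CZ}.

\begin{lemma} \label{sumlemma}
Let $e_1, \ldots, e_s \in \mathcal F$ be linearly independent over $E$. There is a constant $C$ such that, whenever $P_1, \ldots, P_s \in R$ and the monomial $\zeta^\bm$ occurs in some $P_j$,
\[ \nu(P_1e_1 + \cdots + P_se_s) \leq \nu(\zeta^\bm) + C. \]
\end{lemma}

\begin{proof}
Multiplying the $e_j$ by a common denominator only changes $C$, so assume that they are sequences of algebraic integers. Choose $A_0$ such that all $e_j$ have height at most $A_0\ell_n$ for most $n$. Put $y = \sum P_je_j$, and suppose that $\zeta^\bm$ occurs in $P_1$, say. Then $y \neq 0$.

Order $\z^r$ by the value of $\nu(\zeta^\bm)$, breaking ties lexicographically. This total order is invariant under translation. It suffices to treat the least exponent occurring in $P_1$, and after dividing all $P_j$ by a monomial we may assume that this exponent is $0$. We will show that $\nu(y) \leq (2s+1)A_0$.

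Let $Q \subset \z^r$ be a cube, and let $Q'$ be the set of $\bm \in Q$ such that all exponents occurring in $\zeta^\bm P_1, \ldots, \zeta^\bm P_s$ belong to $Q$. Take $Q$ so large that $|Q'| \geq |Q|/2$. Consider the vector $X$ with coordinates
\[ X_{j,\bm} = \zeta^\bm e_j \qquad (1 \leq j \leq s, \ \bm \in Q). \]
These coordinates are linearly independent over $K$. For most $n$, the vector $X_n$ consists of $S$-integers, and $h(X_n) = O(\ell_n)$.

At each $\pl \in S$ take the coordinate forms, with the following exception. At $\pl_0$ and for $\bm \in Q'$, replace $X_{1,\bm}$ by the linear form obtained by expanding $\zeta^\bm y$ in the coordinates of $X$. This form has coefficients in $K$. It is a nonzero multiple of $X_{1,\bm}$ plus a combination of the $X_{1,\bm'}$ with $\bm'$ greater than $\bm$ and the $X_{j,\bm'}$ with $j \geq 2$. The forms at $\pl_0$ are therefore linearly independent.

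Let $\Pi_n$ be the double product in Theorem \ref{subspace}, evaluated at $X_n$. Each replacement multiplies it by $|y_n/e_{1,n}|$. The $S$-units $\zeta^\bm$ contribute nothing, by the product formula. Hence, for most $n$,
\[ \log \Pi_n \leq s|Q| A_0 \ell_n + |Q'| \log |y_n/e_{1,n}|. \]
On the other hand, for each $\eta > 0$ we have $\log \Pi_n > -\eta h(X_n)$ for most $n$. Otherwise Theorem \ref{subspace} would place $X_n$ in one fixed proper subspace for most $n$, giving a $K$-linear relation among the coordinates of $X$. Dividing by $\ell_n$, taking the limit, and letting $\eta \to 0$, we get
\[ |Q'| \, (\nu(y) - \nu(e_1)) \leq s|Q|A_0. \]
Since $\nu(e_1) \leq A_0$, the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{chainprop}}
Choose a basis $e_1, \ldots, e_s$ for the $E$-span of $y_0, b_1, \ldots, b_d$, scaled so that these elements have coordinates in $R$. By (\ref{limitchain}), every $y_i$ lies in the module $W = Re_1 \oplus \cdots \oplus Re_s$, and
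\begin{equation} \label{unrolled}
y_i = \frac{y_0}{z_{a_0} \cdots z_{a_{i-1}}} - \sum_{t=0}^{i-1} \frac{b_{a_t}}{z_{a_t} \cdots z_{a_{i-1}}}.
\end{equation}
The elements $\zeta^\bm e_j$ form a basis of $W$ over $K$. Let $C$ be given by Lemma \ref{sumlemma}, and let $T: W \to W$ be the $K$-linear projection that deletes all terms $\zeta^\bm e_j$ with $\nu(\zeta^\bm) < -C$. Since $\nu(y_i) \geq 0$, the lemma shows that $T(y_i) = y_i$.

Dividing by any $z_a$ lowers the value of $\nu$ on each monomial by at least $1/A$. Only finitely many monomials occur in $y_0, b_1, \ldots, b_d$. So there is an $N$ such that $T$ annihilates every term of (\ref{unrolled}) with at least $N$ factors in its denominator. Applying $T$ to (\ref{unrolled}), we see that for $i \geq N$ the element $y_i$ is determined by $a_{i-N}, \ldots, a_{i-1}$. Thus the $y_i$ take only finitely many values. This is a contradiction, since no three of them are equal. \qed

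\section{Orbits with negative exponent} \label{orbits}

We now prove Theorem \ref{mainintro}. Let $f$ and $x$ satisfy its hypotheses, write $x_t = f^t(x)$, and let $u$ be the itinerary of $x$, which is a sequence over $\mathcal A$. Throughout this section we assume for a contradiction that $u$ is not eventually periodic.

Let $K \subset \real$ be a number field containing the coefficients and partition points of $f$. Choose $S$ so that all nonzero slopes are $S$-units. By induction on $|w|$, both coefficients of $f_w$ have height $O(|w|)$. Implied constants in this section may depend on $f$, $K$ and $x$.

\subsection{Two consequences of Liouville's inequality}

The first says that the orbit cannot return too closely along contracting words.

\begin{lemma} \label{returnlemma}
There is a constant $B$ with the following property. If $s < t < t'$, and both $|\lambda(u[s,t))| < 1$ and $|\lambda(u[t,t'))| < 1$, then the set $\{x_s, x_t, x_{t'}\}$ has diameter at least $e^{-B(t'-s)}$.
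\end{lemma}

\begin{proof}
One of the words $u[s,t)$, $u[t,t')$, $u[s,t')$ has slope in $(0,1)$. Call it $v$, let $\xi \in I_v$ be the point of the orbit at which it starts, and let $y$ be the fixed point of $f_v$. Since $u$ is not eventually periodic, Lemma \ref{trap} gives $y \notin \overline{I_v}$.

By (\ref{cylinder}), there is then a prefix $v'a$ of $v$, with $a \in \mathcal A$, such that $f_{v'}(y) \notin \overline{I_a}$. But $f_{v'}(\xi) \in I_a$, so a partition point $p$ lies strictly between $f_{v'}(\xi)$ and $f_{v'}(y)$. The nonzero numbers $f_{v'}(y) - p$, $\lambda(v')$ and $1 - \lambda(v)$ have height $O(|v|)$. By (\ref{liouville}),
\[ |f_v(\xi) - \xi| = (1 - \lambda(v)) |\xi - y| \geq (1 - \lambda(v)) \frac{|f_{v'}(y) - p|}{|\lambda(v')|} \geq e^{-O(|v|)}. \]
Both $\xi$ and $f_v(\xi)$ belong to $\{x_s, x_t, x_{t'}\}$.
\end{proof}

Call a nonempty word $v$ {\em anchored} if $I_v$ is nonempty and has a partition point as an endpoint. The intervals $I_v$ for words of a given length are disjoint, so there are at most $2k$ anchored words of each length. The next lemma lets us dispense with injectivity. The description of endpoints in its proof is the one underlying Hofbauer's Markov diagram \cite{H}.

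\begin{lemma} \label{anchorlemma}
After increasing $B$, every nonempty word $w$ with $I_w \neq \varnothing$ has an anchored suffix $v$ such that $|\lambda(w)| \geq e^{-B|v|}$.
\end{lemma}

\begin{proof}
By (\ref{cylinder}), the open interval $J = f_w(I_w)$ is the intersection of the intervals $f_v(I_{v_0})$, where $v$ runs over the nonempty suffixes of $w$ and $v_0$ is the first letter of $v$. So each endpoint of $J$ has the form $f_v(p)$, with $p$ an endpoint of $I_{v_0}$. Since $f_v^{-1}(J) \subset I_v \subset I_{v_0}$, the point $p$ is also an endpoint of $I_v$, and so $v$ is anchored.

Let $v$ be the longer of the two suffixes obtained in this way. The length of $J$ is a nonzero element of $K$ of height $O(|v|)$, and it is at most $|\lambda(w)|$. Now apply (\ref{liouville}).
\end{proof}

\subsection{Long words of linear complexity}

The sequence $u$ need not contract uniformly, and we have no bound on its complexity. We therefore work inside long finite words taken from a generic point.

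\begin{proposition} \label{goodwords}
There are constants $\chi > 0$, $0 < \delta \leq 1/4$ and $D \in \n$, and a function $\kappa = \kappa(L) \geq 1$ with $\kappa = o(L)$, such that the following holds. For each $L$, after shifting the time index along the orbit, the word $V = u[0,L)$ satisfies:
\begin{enumerate}
\item $|\lambda(u[s,t))| \leq e^{-\chi(t-s) + \kappa}$ for $0 \leq s \leq t \leq L$;
\item $c_V(m) \leq Dm$ for $\kappa \leq m \leq L/D$;
\item two occurrences in $V$ of a word of length $m \geq \kappa/\delta$ begin at least $\delta m$ apart.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X \subset \mathcal A^\n$ be the orbit closure of $u$ under the shift, and put $\varphi(\omega) = \log|\lambda(\omega_0)|$ for $\omega \in X$. By hypothesis, some weak limit of the empirical measures of $u$ gives $\varphi$ a negative integral. So some ergodic measure on $X$ gives $\varphi$ an integral $-\chi < 0$. Let $\omega \in X$ be generic for this measure. Then
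\[ \kappa(L) := 1 + 2\max_{0 \leq t \leq 2L} \big| \log|\lambda(\omega[0,t))| + \chi t \, \big| = o(L). \]
The word $\omega[0,2L)$ occurs in $u$. Shift the time index so that it equals $u[-L,L)$. Then the inequality in (1) holds for all $-L \leq s \leq t \leq L$.

For (2), put $D_0 = \lceil (B+1)/\chi \rceil$ and $D = 2kD_0$. Given a word $u[t-m,t)$ in $V$, let $w = u[t - D_0m, t)$, which lies in $u[-L,L)$. We have
\[ \log|\lambda(w)| \leq -\chi D_0 m + \kappa \leq -Bm. \]
By Lemma \ref{anchorlemma}, $u[t-m,t)$ is a suffix of an anchored word of length at most $D_0m$. There are at most $Dm$ such anchored words, which proves (2).

For (3), put $\delta = \min(1/4, \chi/(4B+2))$. Suppose that a word of length $m \geq \kappa/\delta$ occurs in $V$ at positions $s$ and $s+q$, where $0 < q < \delta m$. Let $v = u[s,s+q)$ and $j = \lfloor m/q \rfloor$. Then $v^{j+1}$ occurs at position $s$, and $(j-1)q \geq m/2$. By (1),
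\[ |\lambda(v)|^{j-1} \leq e^{-\chi m/2 + \delta m} \leq e^{-2B\delta m} < e^{-2Bq}. \]
In particular $|\lambda(v)| < 1$. The points $x_{s+(j-1)q}$, $x_{s+jq}$ and $x_{s+(j+1)q}$ all lie in $f_v^{j-1}([0,1])$, an interval of length $|\lambda(v)|^{j-1}$. This contradicts Lemma \ref{returnlemma}.
\end{proof}

From now on $L$ is large, $V$ is as in Proposition \ref{goodwords}, and ``right-special'' means right-special in $V$. Put $\varepsilon = \delta/(8D)$. The following is a version for finite words of the window lemma of \cite[Section 5]{DOP}.

\begin{lemma} \label{windowlemma}
Let $\kappa \leq m \leq \varepsilon L$. Among any $Dm+1$ consecutive positions in $[0, L/2]$, there is one at which a right-special word of length $m$ begins.
\end{lemma}

\begin{proof}
Suppose not. By Proposition \ref{goodwords}(2), the same word of length $m$ begins at two of these positions, say $s$ and $s+q$. Each word of length $m$ beginning in $[s, s+q)$ is followed in $V$ by only one letter. By induction on the position, $u[s,L)$ has period $q$. So the word $u[s, L-q)$, which has length at least $L/4$, occurs twice in $V$ at distance $q \leq Dm \leq \delta L/8$. For large $L$ this contradicts Proposition \ref{goodwords}(3).
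\end{proof}

\subsection{Proof of Theorem \ref{mainintro}}
We apply Lemma \ref{windowlemma} at two different lengths.

\medskip
\textbf{Step 1: a close approach to a partition point.}
Take $m = \lfloor \varepsilon L \rfloor$. By Lemma \ref{windowlemma}, there is a time $\tau$ with $m \leq \tau \leq (D+1)m \leq L/2$ such that $w = u[\tau - m, \tau)$ is right-special. Some occurrence of $w$ is followed by a letter other than $u_\tau$. Hence the interval $f_w([0,1])$ contains $x_\tau$ and a point of a different piece, and so it contains a partition point $p$. With $\gamma = \chi\varepsilon/2$, Proposition \ref{goodwords}(1) gives
\begin{equation} \label{close}
|x_\tau - p| \leq |\lambda(w)| \leq e^{-\gamma L}
\end{equation}
for large $L$.

\medskip
\textbf{Step 2: boundedly many blocks.}
Put $\ell = \lceil \sqrt{\kappa L} \, \rceil$, so that $\ell \to \infty$, $\kappa = o(\ell)$ and $\ell = o(L)$. Since $c_V(2\ell) \leq 2D\ell$, some $n \in [\ell, 2\ell)$ satisfies $c_V(n+1) - c_V(n) \leq 2D$. Every word of length $n$ in $V$, except possibly the final one, extends to the right. Therefore, with $G = 2D+1$, there are at most $G$ right-special words of length $n$, and together they have at most $2G$ extensions of length $n+1$.

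Let $t_0 > t_1 > \cdots$ be the positions in $[0,\tau]$ at which a right-special word of length $n$ begins. By Lemma \ref{windowlemma}, we have $\tau - t_0 \leq Dn$ and $t_i - t_{i+1} \leq Dn+1$, and the number of these positions tends to infinity with $L$.

The word $u[t_{i+1}, t_i)$ is determined by the word of length $n+1$ at position $t_{i+1}$, because each further letter is forced until the next right-special word is reached. So there are at most $2G$ possibilities for it. Now put
\[ s_i = t_{Gi}, \qquad v_i = u[s_{i+1}, s_i). \]
There are at most $d = (2G)^G$ distinct words among the $v_i$. Two of the $G+1$ positions $t_{Gi}, \ldots, t_{G(i+1)}$ carry the same word of length $n$, so Proposition \ref{goodwords}(3) gives
\[ \delta \ell \leq |v_i| \leq G(2D\ell + 1). \]
It follows that the coefficients of $f_{v_i}$ have height $O(\ell)$. The slope $\lambda(v_i)$ is an $S$-unit, and for large $L$,
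\begin{equation} \label{blockslope}
|\lambda(v_i)| \leq e^{-\chi\delta\ell + \kappa} \leq e^{-\chi\delta\ell/2}.
\end{equation}

\medskip
\textbf{Step 3: pulling back the partition point.}
Define $y_i = f_{u[s_i,\tau)}^{-1}(p) \in K$. Then $y_i = f_{v_i}(y_{i+1})$ and $h(y_0) = O(\ell)$. Choose $A \geq 2$, independent of $L$, such that $y_0$ and the maps $f_{v_i}$ satisfy the height and slope bounds in Proposition \ref{chainprop}. Let $M$ be the constant given there; it too is independent of $L$.

For large $L$, the points $y_0, \ldots, y_M$ are defined, and $\tau - s_M = O(\ell)$. By (\ref{close}),
\begin{equation} \label{shadow}
|y_i - x_{s_i}| = \frac{|p - x_\tau|}{|\lambda(u[s_i,\tau))|} \leq e^{-\gamma L + O(\ell)} \qquad (0 \leq i \leq M).
\end{equation}
In particular $|y_i| \leq 2$. Proposition \ref{chainprop} now yields indices $i < i' < i'' \leq M$ with $y_i = y_{i'} = y_{i''}$.

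By (\ref{shadow}), the set $\{x_{s_{i''}}, x_{s_{i'}}, x_{s_i}\}$ has diameter at most $2e^{-\gamma L + O(\ell)}$. By (\ref{blockslope}) and Lemma \ref{returnlemma}, it has diameter at least $e^{-O(\ell)}$. Since $\ell = o(L)$, these bounds are incompatible for large $L$, and the theorem is proved. \qed

\section{Cycles, measures and reachability} \label{applications}

\subsection{Proof of Theorem \ref{contractionintro}}
Suppose that some itinerary is not eventually periodic. By Section \ref{itineraries}, a tail of the orbit stays in the regular pieces. Its exponent is negative, contradicting Theorem \ref{mainintro}.

It remains to find the finite set. An orbit that visits a non-regular piece twice ends in a periodic orbit determined by that piece, and there are finitely many such pieces. Any other orbit eventually has itinerary $v^\infty$ for a word $v$ over $\mathcal A$. Replacing $v$ by $vv$, we may assume that $0 < \lambda(v) < 1$. The limit points of the orbit are the images of the fixed point of $f_v$ under the maps $f_{v'}$, for prefixes $v'$ of $v$. This finite set depends only on $v^\infty$ up to shift.

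By Lemma \ref{trap}, all points of $I_v$ have itinerary $v^\infty$. By (\ref{cylinder}), there is a prefix $v'$ such that $f_{v'}(I_v)$ has a partition point as an endpoint. So a shift of $v^\infty$ is the itinerary of every point in a one-sided neighborhood of a partition point. There are only $2k$ such sides, and hence at most $2k$ possibilities for $v^\infty$ up to shift. \qed

\subsection{Proof of Theorem \ref{measureintro}}
A non-regular piece lies in the preimage of a point, so it has measure zero. Thus almost every orbit stays in the regular pieces. If $\int \log|f'| \, d\mu < 0$, then by the ergodic theorem a set of points of positive measure has negative exponent. By Theorem \ref{mainintro}, each such point eventually has itinerary $v^\infty$ with $|\lambda(v)| < 1$, so all limit points of its orbit are algebraic. By Poincar\'e recurrence, almost every point is a limit point of its own orbit. Hence $\mu$ gives positive measure to a countable set, a contradiction.

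If $f$ is injective, let $g$ equal $f^{-1}$ on the image of $f$ and $0$ elsewhere. This is an algebraic piecewise affine map. Since $g \circ f$ is the identity, $g$ preserves $\mu$, and
\[ 0 \leq \int \log|g'| \, d\mu = \int \log|g' \circ f| \, d\mu = -\int \log|f'| \, d\mu. \]
So equality holds. \qed

\subsection{Proof of Theorem \ref{rotationintro}}
Refine the partition so that $\lfloor F \rfloor$ is constant on each piece. Then an eventually periodic itinerary forces the rotation number $\rho$ to be rational. Suppose that $\rho$ is irrational.

The map $f$ is injective on $[0,1)$. Since $F$ has a jump, the image of $f$ misses an open interval $J \subset (0,1)$. The sets $f^n(J)$ are pairwise disjoint, so $\sum_n \int_J (f^n)' \, dx \leq 1$. We can therefore choose $x \in J$ whose orbit avoids the partition points and satisfies $(f^n)'(x) \to 0$.

Poincar\'e's construction of a semiconjugacy uses only the monotonicity of $F$. It gives a nondecreasing $H: \real \to \real$ with $H(y+1) = H(y) + 1$ and $H \circ F = H + \rho$. Up to any given time, the number of visits of $x$ to $(p_{i-1}, p_i)$ differs by at most $2$ from the number of visits of $H(x) + j\rho \bmod 1$ to the arc $(H(p_{i-1}), H(p_i))$. Let $\lambda_i > 0$ be the slope of $f$ on $(p_{i-1}, p_i)$, and put
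\[ \theta = \sum_{i=1}^k \big(H(p_i) - H(p_{i-1})\big) \log \lambda_i. \]
By equidistribution, $\frac1n \log (f^n)'(x) \to \theta$. By the Denjoy--Koksma inequality for the rotation, $\log (f^q)'(x) = q\theta + O(1)$ as $q$ runs over the denominators of the convergents of $\rho$. Since $(f^q)'(x) \to 0$, we have $\theta < 0$. Theorem \ref{mainintro} now shows that the itinerary of $x$ is eventually periodic, a contradiction. \qed

\subsection{Proof of Theorem \ref{reachintro}}
In both classes, every itinerary is eventually periodic. For contractions this is Theorem \ref{contractionintro}. In the other case, Theorem \ref{rotationintro} gives a rotation number $r/q$. The increasing map $F^q - r$ has rotation number $0$, so its orbits are monotone and bounded. Hence each of the sequences $(f^{jq+i}(x))_j$ eventually stays in one piece.

The algorithm computes the points $x_t = f^t(x)$ exactly. It stops when it finds $t < t'$ for which one of the following decidable conditions holds:
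\begin{itemize}
\item $x_t = x_{t'}$; or
\item the itinerary $v$ from time $t$ to time $t'$ is a word over $\mathcal A$, $0 < \lambda(v) < 1$, and the fixed point of $f_v$ lies in $\overline{I_v}$.
\end{itemize}

To see that it stops, suppose that no point repeats. Then the itinerary ends in $v^\infty$ for some word $v$ over $\mathcal A$, and we may take $\lambda(v) > 0$. A bounded orbit of an affine map of slope at least $1$ is constant, so $\lambda(v) < 1$. By Lemma \ref{trap}, the second condition is eventually met.

In the first case, the whole orbit has been computed. In the second, Lemma \ref{trap} shows that the rest of the orbit consists of $|v|$ sequences of the form $\alpha + \beta\lambda(v)^j$, $j \geq 0$, with known algebraic $\alpha$ and $\beta$. If the target $y$ equals $\alpha$, then such a sequence reaches $y$ exactly when $\beta = 0$. Otherwise, it suffices to check the finitely many $j$ with $|\beta|\lambda(v)^j \geq |y - \alpha|$. \qed

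\begin{remark} \rm
Because Theorem \ref{subspace} is ineffective, our proof gives no bound on the periods or on the running time of this algorithm. It also says nothing about orbits with zero or positive exponent, so it does not settle the reachability problem for arbitrary piecewise affine maps.
\end{remark}

\end{document}
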